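\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ThmLetter}{Theorem}
\renewcommand{\theThmLetter}{\Alph{ThmLetter}}
\newtheorem{CorLetter}{Corollary}
\renewcommand{\theCorLetter}{\Alph{CorLetter}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\KL}{\mathbf{KL}}
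\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Sl}{\operatorname{Sl}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\wun}{\mathbf{1}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\bg}{\beta\gamma}

\title[Partial and inverse reductions in all types]{Partial and inverse reductions of affine $\W$-algebras: A slice theorem in all types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct partial reductions and inverse Hamiltonian reductions between the affine $\W$-algebras of any two comparable nilpotent orbits, for every simple Lie algebra and at every level. They are defined in a completion at a point of the Slodowy slice, where the first $\W$-algebra splits as the second one tensored with $\bg$-systems. At non-critical levels we obtain functors between uncompleted modules, compatible with the usual reductions of the Kazhdan--Lusztig category.
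\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a simple Lie algebra. Quantum Hamiltonian reduction attaches to each nilpotent orbit $\OO\subset\g$ and each level $k\in\C$ the affine $\W$-algebra
\begin{equation}
\W^k(\OO)=\HH_{\OO}(\V^k(\g)),
\end{equation}
see \cite{FF90,KRW03}. Write $\OO_1\le\OO_2$ when $\OO_1\subset\overline{\OO}_2$. This order is expected to relate $\W$-algebras in two ways. A \emph{partial reduction} should turn $\W^k(\OO_1)$ and its modules into $\W^k(\OO_2)$ and its modules. An \emph{inverse Hamiltonian reduction} should realize $\W^k(\OO_1)$ inside $\W^k(\OO_2)$ tensored with free fields. Fasquel, Fehily, Fursman and Nakatsuka \cite{FFFN} discuss both expectations and verify them for $\sll_4$. Their paper is our starting point.

Partial reductions were first studied by Madsen--Ragoucy \cite{MR97} and, for finite $\W$-algebras, by Morgan \cite{Mor} and Genra--Juillard \cite{GJ1}. In the affine setting, Genra--Juillard \cite{GJ2} constructed them at all levels for pairs of orbits with compatible good gradings. Fasquel--Nakatsuka \cite{FN} treated a related class at generic levels, which contains all adjacent pairs in type $A$.

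Inverse reductions go back to Semikhatov \cite{Sem94} and Adamovi\'c \cite{Ad19} for $\sll_2$. They were extended to $\sll_3$ \cite{ACG}, to hook types \cite{Feh1,Feh2}, to other small ranks \cite{CFLN,FFFN} and to Virasoro-type reductions in classical types \cite{FKN}. Butson--Nair \cite{BN2} obtained them throughout type $A$ at generic levels.

These constructions need fields of $\W^k(\OO_1)$ that can serve as constraints, or free field realizations adapted to both orbits. Outside type $A$, such data are known only for special pairs. We know of no construction even for the subregular and regular orbits in types $D$ and $E$. There is also reason to doubt that the type $A$ statements persist literally. For the zero and regular orbits, their birational finite analogue is the Gelfand--Kirillov conjecture, which fails in most other types \cite{Pre10}.

A local statement does hold for every pair. By Weinstein's splitting theorem \cite{Wei83}, near a point of $\OO_2$ the Slodowy slice of $\OO_1$ is the product of a symplectic disc and the Slodowy slice of $\OO_2$. Losev quantized such decompositions for enveloping algebras and finite $\W$-algebras, and derived restriction functors from them \cite{Lo10,Lo11}; see also \cite{BN1}. We prove the affine counterpart.

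\subsection*{Main results}
Let $\OO_1\le\OO_2$ be nilpotent orbits of $\g$ and let $S_1$ be a Slodowy slice of $\OO_1$. It is the associated variety of $\W^k(\OO_1)$, and the closure relation means that it meets $\OO_2$. Fix
\begin{equation}
x\in S_1\cap\OO_2,\qquad N=\tfrac12(\dim\OO_2-\dim\OO_1).
\end{equation}
Each field $a\in\W^k(\OO_1)$ has a value $a(x)\in\C$. We filter $\W^k(\OO_1)$ by treating every $a-a(x)$ as a field of conformal weight at least $\frac12$, and denote the completion by $\widehat{\W^k(\OO_1)}_x$. For a graded vertex algebra $U=\bigoplus_\Delta U_\Delta$ we write $\overline U=\prod_\Delta U_\Delta$. All $n$-th products extend to these completions, and $\overline U$ determines $U$ (Lemma \ref{lem:recover}).

\begin{ThmLetter}\label{thm:A}
For all $k\in\C$, there are fields $\beta_1,\dots,\beta_N\in\widehat{\W^k(\OO_1)}_x$ with regular OPEs such that
\[
\HH^n\Big(\widehat{\W^k(\OO_1)}_x\hot\bigotimes_{i=1}^N\bigwedge\nolimits^\bullet_{\varphi_i,\varphi_i^*},\ \sum_{i=1}^N(\beta_i\varphi_i^*)_{(0)}\Big)\simeq\delta_{n,0}\,\overline{\W^k(\OO_2)}.
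\]
\end{ThmLetter}

This partial reduction can be inverted. Below, $\W_k(\OO)$ is the simple quotient of $\W^k(\OO)$, and the $\bg$-fields have weight $\frac12$.

\begin{ThmLetter}\label{thm:B}
For all $k\in\C$, there is an isomorphism
\[
\widehat{\W^k(\OO_1)}_x\simeq\overline{\W^k(\OO_2)\otimes\bg^{\otimes N}}.
\]
It restricts to an embedding of $\W^k(\OO_1)$ with dense image. If $k\ne-h^\vee$, the following also hold.
\begin{enumerate}
\item The embedding descends to $\W_k(\OO_1)\hookrightarrow\overline{\W_k(\OO_2)\otimes\bg^{\otimes N}}$ if and only if $x$ lies in the associated variety of $\W_k(\OO_1)$.
\item It induces an exact, fully faithful functor from grading-restricted $\W^k(\OO_2)$-modules to weak $\W^k(\OO_1)$-modules, which sends simple modules to simple modules.
\end{enumerate}
\end{ThmLetter}

For $\sll_2$, an embedding of this form comes from Semikhatov's by expanding the half-lattice fields as $\mathsf e^{c}=\wun+\beta$ and $\mathsf e^{-c}=\sum_n(-\beta)^n$. Where the earlier embeddings exist they are sharper than ours, since they need no completion. The point of Theorem \ref{thm:B} is that it makes no assumption on the type, the orbits or the level.

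The completion also disappears from the partial reduction of modules. Let $\mathcal C^1(U)$ be the category of $C_1$-cofinite grading-restricted $U$-modules.

\begin{ThmLetter}\label{thm:C}
For $k\neq-h^\vee$, there is a right exact functor
\[
\HH_x\colon\mathcal C^1(\W^k(\OO_1))\longrightarrow\mathcal C^1(\W^k(\OO_2))
\]
with the following properties.
\begin{enumerate}
\item $\HH_x(\W^k(\OO_1))\simeq\W^k(\OO_2)$.
\item $\HH_x(\HH_{\OO_1}(M))\simeq\HH_{\OO_2}(M)$, naturally in finitely generated modules $M$ of the Kazhdan--Lusztig category.
\item $\HH_x(M)\neq0$ if and only if $x$ lies in the associated variety of $M$.
\end{enumerate}
\end{ThmLetter}

The construction uses only the vertex algebra and the point $x$. As a result, an isomorphism between simple $\W$-algebras propagates to larger orbits.

\begin{CorLetter}\label{cor:iso}
Let $k,k'$ be non-critical levels for simple Lie algebras $\g,\g'$, and suppose that $\W_k(\g,\OO_1)\simeq\W_{k'}(\g',\OO_1')$. If a point of the associated variety of this vertex algebra lies in the nilpotent orbits $\OO_2\subset\g$ and $\OO_2'\subset\g'$, then $\W_k(\g,\OO_2)\simeq\W_{k'}(\g',\OO_2')$ as vertex algebras.
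\end{CorLetter}

This applies to collapsing levels in every type. In type $A$ it gives the isomorphisms predicted in \cite[Conjecture 8.11]{AEM}.

The method is not limited to $\W$-algebras. Beem--Meneghelli--Rastelli \cite{BMR} proposed that the vertex algebra of a four-dimensional $\mathcal N=2$ superconformal theory is realized by free fields, one for each dimension of the Higgs branch, together with a lisse vertex algebra. Up to completion, this holds in general.

\begin{ThmLetter}\label{thm:D}
Let $V$ be a simple quasi-lisse conformal vertex algebra, and let $2N$ be the dimension of an irreducible component of its associated variety. Then there are a lisse $\C$-graded vertex algebra $B$ and an embedding $V\hookrightarrow\overline{B\otimes\bg^{\otimes N}}$ with dense image.
\end{ThmLetter}

The proofs rest on one observation. The associated graded of our filtration is not commutative: it contains one free field for each direction of the symplectic leaf through $x$. These fields lift to the completion, where they decouple, as fields of weight $\frac12$ do in Goddard--Schwimmer \cite{GS88}. What remains is a \emph{slice}, and we show that the usual quantum Hamiltonian reduction does not change it. This follows the pattern of \cite{Lo10}. Localizations of vertex algebras over their associated varieties were used earlier in \cite{AKM15,BN2}.

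\subsection*{Organization of the paper}
Section \ref{sec:prelim} fixes notation and states the known results that we use. Section \ref{sec:completion} introduces the completions and Section \ref{sec:darboux} defines slices. The cohomology of the completed BRST complex is computed in Section \ref{sec:vanishing}. The partial and inverse reductions are constructed for algebras in Section \ref{sec:ihr} and for modules in Section \ref{sec:modules}. Section \ref{sec:applications} proves Corollary \ref{cor:iso} and Theorem \ref{thm:D}.

\section{Preliminary}\label{sec:prelim}

For $a$ in a vertex superalgebra $V$ we write $Y(a,z)=\sum_n a_{(n)}z^{-n-1}$ and $\partial a=a_{(-2)}\wun$. On every module the Borcherds identity holds:
\begin{equation}\label{eq:Borcherds}
\begin{split}
&\sum_{j\ge0}\binom mj(a_{(r+j)}b)_{(m+n-j)}\\
&\qquad=\sum_{j\ge0}(-1)^j\binom rj\Big(a_{(m+r-j)}b_{(n+j)}-(-1)^{r+|a||b|}\,b_{(n+r-j)}a_{(m+j)}\Big).
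\end{split}
\end{equation}
The cases $r=0$ and $m=0$ are the commutator formula and the iterate formula.

For a module $M$, let $C_2(M)$ be the span of the vectors $a_{(-2)}m$. The \emph{associated variety} $X_V$ is the set of characters of the Poisson superalgebra $R_V=V/C_2(V)$, and $a(x)$ is the value of $x\in X_V$ on $a\in V$. The associated variety $X_M$ is the support of the $R_V$-module $M/C_2(M)$. We call $V$ \emph{lisse} if $\dim R_V<\infty$, and \emph{quasi-lisse} if $R_V$ is finitely generated and $X_V$ has finitely many symplectic leaves.

A vertex algebra $U$ is \emph{conical} if it is finitely strongly generated and $\frac12\Z_{\ge0}$-graded with $U_0=\C\wun$. Its \emph{cone point} $o\in X_U$ is the character vanishing on $U_{>0}$. Suppose that $U$ is also conformal. A module $M$ is \emph{grading-restricted} if it is the sum of finite-dimensional generalized $L_0$-eigenspaces $M_h$, only finitely many of which have $\operatorname{Re}h$ below any given bound. We then put $\overline M=\prod_hM_h$. Such a module is \emph{$C_1$-cofinite} if the span $C_1(M)$ of the $a_{(-1)}m$, $a\in U_{>0}$, has finite codimension. By the graded Nakayama lemma, this means that $M/C_2(M)$ is finitely generated over $R_U$.

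Let $Y$ be a finite-dimensional superspace with an even super-skew-symmetric form, possibly degenerate. We denote by $\F(Y)$ the vertex superalgebra freely generated by $Y$, in weight $\frac12$, with
\begin{equation}
y(z)y'(w)\sim\frac{\langle y,y'\rangle}{z-w}.
\end{equation}
As a space, $\F(Y)=\operatorname{Sym}(\C[\partial]\otimes Y)$. The modes $y_{(n)}$ act by multiplication for $n<0$ and by constant vector fields for $n\ge0$. Examples are $\bg^{\otimes N}=\F(\C^{2N})$ and the $bc$-system $\bigwedge^\bullet_{\varphi,\varphi^*}$.

We identify $\g$ with $\g^*=X_{\V^k(\g)}$ by the normalized invariant form. Let $(e,h,f)$ be an $\sll_2$-triple with $f\in\OO$, and let $\g=\bigoplus_j\g_j$ be the grading by $\operatorname{ad}(h/2)$. The Slodowy slice is $S_f=f+\g^e$, where $\g^e\subset\g_{\ge0}$. Choose a homogeneous basis $\{a_\alpha\}$ of $\g_+=\g_{>0}$, with structure constants $c_{\alpha\beta}^\gamma$, and put
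\begin{equation}
\G=\F(\g_{1/2})\otimes\bigotimes_\alpha\bigwedge\nolimits^\bullet_{\varphi_\alpha,\varphi_\alpha^*},
\end{equation}
where $\g_{1/2}$ carries the form $-(f|[a,b])$. Let $\Phi_\alpha\in\F(\g_{1/2})$ be the generator attached to $a_\alpha$ if $a_\alpha\in\g_{1/2}$, and $0$ otherwise. The BRST complex of a $\V^k(\g)$-module $M$ is $C(M)=M\otimes\G$, with differential $Q_{(0)}$, where
\begin{equation}
Q=\sum_\alpha\big(a_\alpha-(f|a_\alpha)+\Phi_\alpha\big)\varphi_\alpha^*-\frac12\sum_{\alpha,\beta,\gamma}c_{\alpha\beta}^\gamma\varphi_\alpha^*\varphi_\beta^*\varphi_\gamma .
\end{equation}
One has $Q_{(0)}Q=0$ \cite{KRW03}. The cohomology in degree $0$ is denoted by $\HH_\OO(M)$.

The Kazhdan--Lusztig category $\KL^k(\g)$ consists of the graded $\V^k(\g)$-modules on which $\g[t]$ acts locally finitely. We call $P\in\KL^k(\g)$ \emph{induced} if it is induced from a finite-dimensional graded $\g[t]$-module $P_0$. Every object is a sum of quotients of induced modules.

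\begin{theorem}[{\cite{KW04}, \cite[\S4]{Ara15a}, \cite[\S7]{Ara15b}, \cite{GG02}}]\label{thm:known}
Let $k\in\C$.
\begin{enumerate}
\item The vertex algebra $\W^k(\OO)$ is conical, and is freely generated by $\dim\g^e$ fields of weights at least $1$. It is conformal if $k\ne-h^\vee$.
\item The functor $\HH_\OO$ is exact on $\KL^k(\g)$.
\item Let $M\in\KL^k(\g)$ be finitely generated. Reducing a cocycle modulo $C_2$, setting the generators of $\G$ to zero and restricting to $S_f$ gives an isomorphism
\[
\HH_\OO(M)/C_2(\HH_\OO(M))\xrightarrow{\ \simeq\ }\big(M/C_2(M)\big)\otimes_{\C[\g]}\C[S_f].
\]
In particular $R_{\W^k(\OO)}\simeq\C[S_f]$, with cone point $f$. If $k\ne-h^\vee$, then $\HH_\OO(M)\in\mathcal C^1(\W^k(\OO))$.
\end{enumerate}
\end{theorem}

\section{Completions of vertex algebras}\label{sec:completion}

By a \emph{filtration} of a vertex superalgebra $V$ and of a module $M$, we mean decreasing $\Z$-indexed filtrations with $F^0V=V$, $F^0M=M$ and
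\begin{equation}\label{eq:filt}
(F^pV)_{(n)}F^qM\subset F^{p+q-2n-2}M\qquad(p,q,n\in\Z),
\end{equation}
including for $M=V$. Then $\gr V$ is a vertex superalgebra in which $\gr^pV$ has weight $p/2$, and $\gr M$ is a module over it. We refer to the class of $m\in F^pM$ in $\gr^pM$ as its symbol.

Fix $x\in X_V$ and let $\m_x=\{a\in V\mid a(x)=0\}$. Let $\n\subset\m_x$ be a subspace which strongly generates $V$ and such that $\C\wun\oplus\n$ is closed under the $n$-th products for $n\ge0$. One may always take $\n=\m_x$. Define $F_x^pM$ as the span of the monomials
\begin{equation}\label{eq:monomial}
a^1_{(-n_1-1)}\cdots a^r_{(-n_r-1)}m\qquad(a^i\in\n,\ n_i\ge0,\ m\in M)
\end{equation}
whose \emph{degree} $\sum_i(2n_i+1)$ is at least $p$.

\begin{lemma}\label{lem:filt}
The subspaces $F_x^p$ satisfy \eqref{eq:filt} and do not depend on $\n$.
\end{lemma}

\begin{proof}
We first show that $a_{(n)}F^q_xM\subset F_x^{q-2n-1}M$ for $a\in\n$. This is clear for $n<0$. For $n\ge0$ we use induction on the length $r$ of the monomial \eqref{eq:monomial}; the case $r=0$ is empty.

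Commute $a_{(n)}$ past the first factor $b_{(-l-1)}$. The commutator is a combination of the modes $(a_{(j)}b)_{(n-l-1-j)}$ with $0\le j\le n$, and we need each of them to raise the degree of the remaining monomial by at least $2l-2n$. Write $a_{(j)}b=c\wun+b'$ with $b'\in\n$. The scalar term contributes only when $j=n-l$, and then $2l-2n\le0$. By induction, the mode of $b'$ raises the degree by at least $2l-2n+2j+1$.

Next, $F_x^pV$ is spanned by monomials of degree at least $p$ applied to $\wun$. For such a monomial $v=a_{(-l-1)}v'$, the iterate formula expresses $v_{(n)}$ through the operators $a_{(-l-1-j)}v'_{(n+j)}$ and $v'_{(n-l-1-j)}a_{(j)}$. Induction on the length gives \eqref{eq:filt}.

Finally, $F^1_xV=\m_x$ for any $\n$. By \eqref{eq:filt}, the filtration defined by $\m_x$ is contained in the one defined by $\n$. The other inclusion is obvious.
\end{proof}

We have $\gr^0V=\C\wun$, and $\gr^1V$ is the Zariski cotangent space $T_x^*$ of $\operatorname{Spec}R_V$. Also $\gr^0M$ is the fibre $M(x)$ of $M/C_2(M)$ at $x$. For weight reasons, the elements of $\gr^1V$ have the OPEs of free fields, for the form $\langle a,b\rangle=\{a,b\}(x)$. Hence there are surjections
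\begin{equation}\label{eq:surj}
\F(T_x^*)\twoheadrightarrow\gr V,\qquad\F(T_x^*)\otimes M(x)\twoheadrightarrow\gr M.
\end{equation}

\begin{lemma}\label{lem:induced}
For $V=\V^k(\g)$ and an induced module $M=P$, the maps \eqref{eq:surj} are bijective and $P(x)=P_0$.
\end{lemma}

\begin{proof}
Take for $\n$ the span of the elements $\mathring a=a-(x|a)$, $a\in\g$. Their negative modes satisfy the commutation relations of $t^{-1}\g[t^{-1}]$, and a commutator has larger degree than the product of its two entries. By the PBW theorem, the ordered monomials of degree at least $p$, applied to a basis of $P_0$, form a basis of $F^p_xP$.
\end{proof}

Put $\widehat V_x=\varprojlim V/F_x^pV$ and $\widehat M_x=\varprojlim M/F^p_xM$. All products extend by continuity. The $j$-th term on either side of \eqref{eq:Borcherds} maps $M$ into $F^{2j-c}M$, where $c$ depends only on $m,n,r$. Hence \eqref{eq:Borcherds} remains true as an identity of convergent series, although an OPE may now have poles of unbounded order. The filtration of a quotient is the image filtration, so
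\begin{equation}\label{eq:quot}
\widehat{(M/I)}_x=\widehat M_x\big/(\text{closure of the image of }I).
\end{equation}

\begin{definition}
A \emph{complete vertex algebra} is a complete filtered superspace $A=F^0A$ with a vacuum and $n$-th products satisfying the vacuum axioms, \eqref{eq:filt} and \eqref{eq:Borcherds}. We require that $\gr^1A$ is finite-dimensional and that $\gr A$ is a non-zero quotient of $\F(\gr^1A)$. A \emph{complete module} $M$ is defined in the same way, with $\gr^0M$ finite-dimensional and $\gr M$ a quotient of $\F(\gr^1A)\otimes\gr^0M$.
\end{definition}

Isomorphisms are required to respect the filtrations, and $\hot$ denotes the completed tensor product. These spaces are inverse limits of finite-dimensional ones, so continuous linear maps between them have closed images. If $R_V$ is finitely generated and $\dim M(x)<\infty$, then $\widehat V_x$ is a complete vertex algebra and $\widehat M_x$ is a complete module.

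Completing at a cone point loses no information.

\begin{lemma}\label{lem:cone}
Let $U$ be conical. Then $\widehat U_o=\overline U$. If $U$ is conformal, then $\widehat Z_o=\overline Z$ for $Z\in\mathcal C^1(U)$, and every complete $\overline U$-module is of this form, with $Z$ its space of $L_0$-finite vectors.
\end{lemma}

\begin{proof}
Let $Z$ be $U$ or an object of $\mathcal C^1(U)$. For homogeneous $b\in U_{>0}$, the mode $b_{(-n-1)}$ raises the weight by at least $n+\frac12$. So $F_o^pZ$ is a graded subspace whose weights have real part at least $h_0+p/2$, for a constant $h_0$. It has finite codimension by \eqref{eq:surj}. Thus $\widehat Z_o=\overline Z$.

Conversely, let $M$ be a complete $\overline U$-module. Then $F^pM$ is the closed span of the monomials \eqref{eq:monomial} of degree at least $p$ in homogeneous elements of $U_{>0}$. The continuous operator $L_0$ therefore preserves $F^pM$, and its eigenvalues on $\gr^pM$ have real part at least $h_0+p/2$. Hence $M$ is the product of finite-dimensional generalized eigenspaces $Z_h$. Their direct sum $Z$ is a grading-restricted $U$-module, and $F^p_oZ$ is dense in $F^pM$. In particular $Z/C_1(Z)=\gr^0M$.
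\end{proof}

\begin{lemma}\label{lem:recover}
If $U,U'$ are conical and $\overline U\simeq\overline{U'}$, then $U\simeq U'$ as vertex algebras.
\end{lemma}

\begin{proof}
Identify both completions with $A$. Let $\mathbf G$ be the pro-algebraic group of pairs $(g,s)$, where $s\in\C^\times$ and $g$ is a filtered linear automorphism of $A$ with
\[
g\wun=\wun,\qquad g(a_{(n)}b)=s^{-2n-2}(ga)_{(n)}(gb).
\]
The kernel of $\mathbf G\to\mathrm{GL}(\gr^1A)\times\C^\times$ acts trivially on $\gr A$, so it is pro-unipotent. Hence every torus of $\mathbf G$ lies in a maximal one, and the maximal tori are conjugate.

The two gradings give one-parameter subgroups $\rho,\rho'$ of $\mathbf G$, each of the form $t\mapsto(t^{2\Delta},t)$. Choose $(g,s)$ such that $g\rho'g^{-1}$ commutes with $\rho$. After multiplying by a value of $\rho$, we may assume $s=1$. Two commuting actions with finite-dimensional weight spaces have the same finite vectors. So $g$ maps $U'$ isomorphically onto $U$.
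\end{proof}

\section{Free fields and slices}\label{sec:darboux}

Let $A$ be a complete vertex algebra and let $E\subset\gr^1A$ be a subspace on which the form is non-degenerate. By \eqref{eq:surj} and the Stone--von Neumann theorem,
\begin{equation}\label{eq:SvN}
\gr A=B\otimes\F(E),
\end{equation}
where $B$ is generated by $E^\perp$. A \emph{Darboux map} is an even linear map $\phi\colon E\to F^1A$ which lifts the inclusion and satisfies
\begin{equation}
\phi(y)_{(n)}\phi(y')=\delta_{n,0}\langle y,y'\rangle\wun\qquad(n\ge0).
\end{equation}
For a complete module $M$, let $\Omega_\phi(M)$ be the space of vectors killed by all $\phi(y)_{(n)}$ with $n\ge0$.

\begin{proposition}\label{prop:split}
The space $\Omega_\phi(A)$ is a complete vertex algebra with $\gr^1=E^\perp$, and $\Omega_\phi(M)$ is a complete module over it with $\gr^0=\gr^0M$. There are compatible isomorphisms, natural in $M$,
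\[
A\simeq\Omega_\phi(A)\hot\F(E),\qquad M\simeq\Omega_\phi(M)\hot\F(E).
\]
\end{proposition}

\begin{proof}
By the commutator formula, the modes of $\phi(E)$ satisfy the same relations as in $\F(E)$. Choose a basis $\{p_i\}$ of the annihilation modes, each of the form $\phi(y)_{(n)}$ with $n\ge0$. Let $\{q_i\}$ be the dual creation modes, so that $[p_i,q_j]=\delta_{ij}$. Then $p_i$ lowers the filtration by $2n+1$ and $q_i$ raises it by $2n+1$. Set
\begin{equation}\label{eq:proj}
\pi=\prod_i\sum_{l\ge0}\frac{(-1)^l}{l!}\,q_i^lp_i^l.
\end{equation}
Each term of the expanded product preserves the filtration and maps $M$ into $F^cM$, where $c$ is the total degree of its $q_i$'s. So $\pi$ converges. It satisfies $p_i\pi=0$ and is the identity on $\Omega_\phi(M)$.

The same formula projects $\gr M$ onto its vacuum space for $\F(E)$. Hence this vacuum space is $\gr\Omega_\phi(M)$. Applying creation modes gives a map $\Omega_\phi(M)\hot\F(E)\to M$. It is bijective on associated graded spaces, and so is an isomorphism.

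By the commutator formula, the modes of elements of $\Omega_\phi(A)$ commute with all modes of $\phi(E)$. Thus $\Omega_\phi(A)$ is closed under products and acts on $\Omega_\phi(M)$. The iterate formula shows that the isomorphisms respect the products.
\end{proof}

For even $u\in F^2A$, the derivation $u_{(0)}$ preserves the filtration, so $\exp(u_{(0)})$ is defined on each finite-dimensional quotient. We call a convergent product of such exponentials an \emph{inner automorphism}. It acts on $A$ and, compatibly and naturally, on every complete module.

\begin{theorem}\label{thm:darboux}
\begin{enumerate}
\item Darboux maps exist for every $E$. If $A$ has an additional grading for which $E$ is homogeneous, they can be chosen to preserve it.
\item Let $E,E'$ be complements to the radical of $\gr^1A$, with Darboux maps $\phi,\phi'$. Then some inner automorphism maps $\phi(E)$ onto $\phi'(E')$.
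\end{enumerate}
\end{theorem}

The proof uses the following form of the Poincar\'e lemma. For an even linear map $\eta\colon E\to\gr A$, put
\[
(\delta\eta)_\lambda(y,y')=[y_\lambda\eta(y')]+[\eta(y)_\lambda y'].
\]

\begin{lemma}\label{lem:poincare}
\begin{enumerate}
\item If $\delta\eta=0$, then $\eta(y)=u_{(0)}y$ for some even $u\in\gr A$.
\item Let $\theta_\lambda\colon E\otimes E\to(\gr A)[\lambda]$ be even, skew-symmetric in the sense of $\lambda$-brackets, and such that
\[
[y_\lambda\theta_\mu(y',y'')]-(-1)^{|y||y'|}[y'_\mu\theta_\lambda(y,y'')]=[\theta_\lambda(y,y')_{\lambda+\mu}y''].
\]
Then $\theta=\delta\eta$ for some $\eta$.
\end{enumerate}
The solutions can be chosen compatibly with the weight and with any additional grading.
\end{lemma}

\begin{proof}
The abelian Lie conformal superalgebra $\C[\partial]\otimes E$ acts on $\gr A$ by $\lambda$-brackets. The two claims say that its reduced cohomology \cite{BKV99} vanishes in degrees $1$ and $2$.

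The reduced complex is $K^\bullet/\partial K^\bullet$. Here $K^q$ consists of the skew-symmetric maps $E^{\otimes q}\to(\gr A)[\lambda_1,\dots,\lambda_q]$, and $\partial$ acts on it by $\partial+\sum_i\lambda_i$. The complex $K^\bullet$ is the Chevalley--Eilenberg complex, with finitely supported cochains, of the supercommuting operators $y_{(n)}$, $n\ge0$. By \eqref{eq:SvN}, it is $B$ tensored with the de Rham complex of the polynomial superalgebra $\F(E)$.

Contraction with the Euler vector field of $\F(E)$ commutes with $\partial$. Its bracket with the differential is multiplication by the sum of the polynomial degree and the form degree. This is invertible on $K^q$ for $q\ge1$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:darboux}]
(1) For any lift $\phi$, put
\[
\theta_n(y,y')=\phi(y)_{(n)}\phi(y')-\delta_{n,0}\langle y,y'\rangle\wun .
\]
Suppose that $\theta_n(y,y')\in F^{p-2n}A$ for all $n\ge0$. This holds for $p=1$. Let $\theta_\lambda$ be the sum over $n$ of $\lambda^n/n!$ times the symbol of $\theta_n$ in $\gr^{p-2n}A$. It is a polynomial in $\lambda$.

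Taking symbols in skew-symmetry and in the commutator formula shows that $\theta_\lambda$ satisfies the hypotheses of Lemma \ref{lem:poincare}(2). So $\theta=\delta\eta$ with $\eta\colon E\to\gr^{p+1}A$. Subtract from $\phi$ a lift of $\eta$. The terms quadratic in $\eta$ lie in $F^{2p-2n}A\subset F^{p+1-2n}A$, so the assumption now holds with $p+1$. The successive corrections converge to a Darboux map.

(2) Write $E'=\{y+r(y)\mid y\in E\}$, where $r$ takes values in the radical. A suitable quadratic expression $u\in\gr^2A$ in $r(E)$ and $E$ satisfies $u_{(0)}y=r(y)$, and $u_{(0)}$ kills the radical. Exponentiating a lift of $u$ reduces us to the case $E=E'$.

Suppose now that $\phi'-\phi$ takes values in $F^{p+1}A$, with $p\ge1$. Its symbol $\eta$ satisfies $\delta\eta=0$, so $\eta(y)=u_{(0)}y$ with $u\in\gr^{p+2}A$. Lift $u$ to $F^{p+2}A$. Then $\exp(u_{(0)})\circ\phi$ agrees with $\phi'$ modulo $F^{p+2}A$. The product of these exponentials converges.
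\end{proof}

\begin{definition}
Let $\phi$ be a Darboux map on a complement to the radical of $\gr^1A$. The \emph{slice} of $A$ is $\Sl(A)=\Omega_\phi(A)$, and the slice of a complete module is $\Sl(M)=\Omega_\phi(M)$.
\end{definition}

By Theorem \ref{thm:darboux}(2), two choices give isomorphic algebras and, compatibly, naturally isomorphic functors. If $E_1$ is non-degenerate, then a Darboux map for $A$ together with $E_1$ is a Darboux map for $A\hot\F(E_1)$. Therefore
\begin{equation}\label{eq:stable}
\Sl(A\hot\F(E_1))\simeq\Sl(A),\qquad\Sl(M\hot\F(E_1))\simeq\Sl(M).
\end{equation}

\section{Cohomology vanishing}\label{sec:vanishing}

In this section $\W=\W^k(\OO)$, the level is arbitrary, and $x$ is any point of $S_f$. We filter the BRST complex $C=C(\V^k(\g))$ and its modules at the point $(x,0)$. By Lemma \ref{lem:filt}, the completion of $C(M)$ is $\widehat C(M)=\widehat M_x\hot\G$.

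\begin{theorem}\label{thm:BRST}
There are a non-degenerate superspace $E$ and isomorphisms
\[
\widehat M_x\hot\G\simeq\widehat{\HH_\OO(M)}_x\hot\F(E),
\]
natural in finitely generated $M\in\KL^k(\g)$. For $M=\V^k(\g)$ this is an isomorphism of complete vertex algebras, and the others are compatible with it. Moreover,
\[
\HH^n(\widehat C(M))\simeq\delta_{n,0}\,\widehat{\HH_\OO(M)}_x,\qquad\gr\W=\F(T_x^*S_f).
\]
\end{theorem}

\begin{proof}
\emph{Step 1: the associated graded complex.}
By Lemma \ref{lem:induced}, $\gr C=\F(Y)$, where $Y$ is the sum of $\g$, $\g_{1/2}$ and the span of the ghosts. The form on $\g$ is $(x|[a,b])$, and the radical of $Y$ is the centralizer $\g^x$.

Since $x-f\in\g_{\ge0}$, we have $(x|a_\alpha)=(f|a_\alpha)$. Hence $Q\in F^2C$, with symbol
\[
Q_2=\sum_\alpha\theta_\alpha\varphi^*_\alpha,\qquad\theta_\alpha=\mathring a_\alpha+\Phi_\alpha\in Y.
\]
The span $\Theta$ of the $\theta_\alpha$ is isotropic, by the choice of the form on $\g_{1/2}$. It meets the radical trivially. Indeed, if $a\in\g_+$ has lowest component $a_j\ne0$, then $[x,a]$ has the non-zero component $[f,a_j]$.

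We can therefore choose a subspace $\Gamma\subset\g\oplus\g_{1/2}$ paired perfectly with $\Theta$. Let $E$ be the sum of $\Theta$, $\Gamma$ and the span of the ghosts. It is non-degenerate, and $Q_2\in\F(E)$. The differential $d_0=(Q_2)_{(0)}$ maps the span of the $\varphi_\alpha$ isomorphically onto $\Theta$, and $\Gamma$ isomorphically onto the span of the $\varphi_\alpha^*$. So $E$ is acyclic. The space $E^\perp$ lies in cohomological degree $0$, is killed by $d_0$, and has dimension
\begin{equation}\label{eq:dim}
\dim\g+\dim\g_{1/2}-2\dim\g_+=\dim\g^e .
\end{equation}

Extend a contracting homotopy of $E$ by zero on $E^\perp$, and then to a derivation $\kappa$ of $\operatorname{Sym}(\C[\partial]\otimes Y)$ commuting with $\partial$. The operator $[d_0,\kappa]$ counts the factors from $\C[\partial]\otimes E$. It follows that
\begin{equation}\label{eq:acyclic}
\HH^\bullet(\F(E),d_0)=\C\wun,\qquad\HH^1(\gr C/\partial\gr C,\ d_0)=0.
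\end{equation}

\emph{Step 2: the differential can be made quadratic.}
Write $\widehat C=\widehat C(\V^k(\g))$. Let $\phi\colon E\to\widehat C$ be a Darboux map preserving the cohomological degree, extended to $\F(E)$. The space $\widehat C/\partial\widehat C$ is a complete filtered Lie superalgebra under the $0$-th product. Its associated graded is $\gr C/\partial\gr C$, because $\partial$ is injective on $\gr^{>0}C$.

In this Lie superalgebra, suppose that $Q=\phi(Q_2)+Q'$ with $Q'\in F^p$. This holds for $p=3$. Both $Q$ and $\phi(Q_2)$ square to zero, and $[Q',Q']\in F^{2p-2}\subset F^{p+1}$. So the symbol of $Q'$ is $d_0$-closed. By \eqref{eq:acyclic} it equals $d_0u$, where $u\in\gr^pC$ has cohomological degree $0$. Lift $u$ and replace $\phi$ by $\exp(-u_{(0)})\circ\phi$. The assumption then holds with $p+1$.

In the limit we obtain a Darboux map with $Q-\phi(Q_2)\in\partial\widehat C$. Thus $Q_{(0)}=\phi(Q_2)_{(0)}$ on every complete module. Put $\Omega(M)=\Omega_\phi(\widehat C(M))$. Proposition \ref{prop:split} gives an isomorphism of complexes
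\begin{equation}\label{eq:splitC}
\widehat C(M)\simeq\Omega(M)\hot(\F(E),d_0).
\end{equation}
By \eqref{eq:acyclic}, the projector $\pi$ of \eqref{eq:proj} identifies the cohomology of $\widehat C(M)$ with $\Omega(M)$. This lies in degree $0$, since $\gr\Omega(M)$ is a quotient of $\F(E^\perp)\otimes M(x)$.

\emph{Step 3: induced modules.}
The map $C(M)\to\widehat C(M)$ induces on cohomology a natural map
\[
\rho_M\colon\HH_\OO(M)\to\Omega(M),\qquad[z]\mapsto\pi(z).
\]
For $M=\V^k(\g)$ it is a homomorphism of algebras $\rho$, and the other $\rho_M$ are compatible with it. By Theorem \ref{thm:known}(3), the composite of $\rho$ with the projection to $\gr^0=\C$ is evaluation at $x$. So $\rho(\m_x)\subset F^1$, and every $\rho_M$ is filtered by \eqref{eq:filt}.

We claim that $\gr^1\rho\colon T_x^*S_f\to E^\perp$ is bijective. Let $z\in F^1C$ be a cocycle of degree $0$. Its symbol lies in $E^\perp\oplus\Theta$, and the symbol of $\pi(z)$ is the component in $E^\perp$. The elements of $\Theta$, viewed as linear forms, vanish on $T_xS_f=\g^e$. So the restriction to $T_xS_f$ of the symbol of $\pi(z)$ is the differential at $x$ of the function defined by $[z]$. Thus $\gr^1\rho$ is injective, and \eqref{eq:dim} proves the claim.

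Now let $P$ be induced. By \eqref{eq:surj} and Lemma \ref{lem:induced}, we have maps
\[
\F(T_x^*S_f)\otimes\HH_\OO(P)(x)\twoheadrightarrow\gr\HH_\OO(P)\xrightarrow{\ \gr\rho_P\ }\gr\Omega(P)=\F(E^\perp)\otimes P(x).
\]
The map $\HH_\OO(P)(x)\to P(x)$ is bijective by Theorem \ref{thm:known}(3). So the composite is bijective, and hence both maps are. Therefore $\rho_P$ extends to an isomorphism $\widehat{\HH_\OO(P)}_x\simeq\Omega(P)$. Taking $P=\V^k(\g)$ also gives $\gr\W=\F(T_x^*S_f)$.

\emph{Step 4: arbitrary modules.}
Choose an exact sequence $\bigoplus_iP_i\to P\to M\to0$ with $P$ and the $P_i$ induced. By Theorem \ref{thm:known}(2) and \eqref{eq:quot}, $\widehat{\HH_\OO(M)}_x$ is the quotient of $\widehat{\HH_\OO(P)}_x$ by the closed span of the images of the $\widehat{\HH_\OO(P_i)}_x$. The projector $\pi$ is natural and continuous. Hence, by \eqref{eq:quot} again, $\Omega(M)$ is the quotient of $\Omega(P)$ by the closed span of the images of the $\Omega(P_i)$. Step 3 now gives $\widehat{\HH_\OO(M)}_x\simeq\Omega(M)$. Together with \eqref{eq:splitC}, this proves the theorem.
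\end{proof}

\section{Partial and inverse Hamiltonian reductions}\label{sec:ihr}

We return to the setting of the introduction. Write $\W_i=\W^k(\OO_i)$, let $S_i=S_{f_i}$, and fix $x\in S_1\cap\OO_2$.

\begin{theorem}\label{thm:slice}
For all $k\in\C$, there is an isomorphism $\Sl\big((\widehat{\W}_1)_x\big)\simeq\overline{\W}_2$. There are also compatible isomorphisms
\[
\Sl\big(\widehat{\HH_{\OO_1}(M)}_x\big)\simeq\widehat{\HH_{\OO_2}(M)}_{f_2},
\]
natural in finitely generated $M\in\KL^k(\g)$.
\end{theorem}

\begin{proof}
Let $G$ be the simply connected group with Lie algebra $\g$, and choose $g\in G$ with $gf_2=x$. It acts on $\V^k(\g)$ and, compatibly and naturally, on every $M\in\KL^k(\g)$. It carries the filtration at $f_2$ to the filtration at $x$. Apply Theorem \ref{thm:BRST} to $x\in S_1$ and to $f_2\in S_2$, and use \eqref{eq:stable}. We obtain
\[
\Sl\big(\widehat{\HH_{\OO_1}(M)}_x\big)\simeq\Sl(\widehat M_x)\simeq\Sl(\widehat M_{f_2})\simeq\Sl\big(\widehat{\HH_{\OO_2}(M)}_{f_2}\big).
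\]
For $M=\V^k(\g)$ these are isomorphisms of algebras, and the others are compatible with them.

The generators of $\W_2$ have weight at least $1$, so their Poisson brackets have positive weight and vanish at the cone point $f_2$. Hence the last slice is the whole completion. For $M=\V^k(\g)$ it equals $\overline{\W}_2$, by Lemma \ref{lem:cone}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A} and of the first part of Theorem \ref{thm:B}]
By Theorem \ref{thm:darboux}, Proposition \ref{prop:split} and Theorem \ref{thm:slice},
\[
(\widehat{\W}_1)_x\simeq\overline{\W}_2\hot\F(E_x)
\]
for an even symplectic space $E_x$. Comparing the spaces $\gr^1$ gives $\dim E_x=\dim S_1-\dim S_2=2N$. So the right-hand side is $\overline{\W_2\otimes\bg^{\otimes N}}$.

The image of $\W_1$ is dense by construction. To see that $\W_1$ embeds, let $a^i$ be its free generators. The ordered monomials in the negative modes of the $a^i-a^i(x)$, applied to $\wun$, form a basis of $\W_1$. By Theorem \ref{thm:BRST}, their symbols form a basis of $\gr\W_1$. Hence no non-zero combination of them lies in every $F_x^p$.

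For Theorem \ref{thm:A}, take for $\beta_1,\dots,\beta_N$ the $\beta$-fields of this decomposition. The complex is then $\overline{\W}_2$ tensored with the free field algebra of an acyclic complex. The homotopy used for \eqref{eq:acyclic} contracts the second factor onto $\C\wun$.
\end{proof}

\section{Reductions for modules}\label{sec:modules}

Let $k\ne-h^\vee$. We fix a Darboux map for $(\widehat{\W}_1)_x$ and the isomorphism of Theorem \ref{thm:slice}.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $M\in\mathcal C^1(\W_1)$. The fibre $M(x)$ is finite-dimensional, so $\Sl(\widehat M_x)$ is a complete $\overline{\W}_2$-module. Define $\HH_x(M)$ as its space of $L_0$-finite vectors, where $L_0$ belongs to $\W_2$. By Lemma \ref{lem:cone} and Proposition \ref{prop:split}, $\HH_x(M)\in\mathcal C^1(\W_2)$, and
\begin{equation}\label{eq:module}
\widehat M_x\simeq\overline{\HH_x(M)\otimes\bg^{\otimes N}},\qquad\HH_x(M)/C_1(\HH_x(M))\simeq M(x).
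\end{equation}
The second isomorphism gives (3). Properties (1) and (2) follow from Theorem \ref{thm:slice} by taking $L_0$-finite vectors.

The functor $M\mapsto\widehat M_x$ is right exact, by \eqref{eq:quot} and because images are closed. Applying the natural projector $\pi$ and taking generalized $L_0$-eigenspaces are exact operations. So $\HH_x$ is right exact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(1)]
Let $V=\W_k(\OO_1)$ and suppose that $x\in X_V$. By Theorem \ref{thm:C}, $\HH_x(V)=\W_2/J$ for a proper ideal $J$. By \eqref{eq:module},
\begin{equation}\label{eq:simple}
\widehat V_x\simeq\overline{(\W_2/J)\otimes\bg^{\otimes N}}
\end{equation}
as a quotient of $(\widehat{\W}_1)_x$. The algebra $\W_2/J$ maps onto $\W_k(\OO_2)$, so the embedding descends to $V$. It is injective because $V$ is simple.

Conversely, suppose that the embedding descends. Evaluation at $x$ is its composite with the projection to weight $0$, so it factors through $V$. Hence $x\in X_V$.
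\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(2)]
Put $U=\W_2\otimes\bg^{\otimes N}$. Let $P$ be a grading-restricted $U$-module, with graded dual $P'$. For $u\in U_\Delta$, the transpose $u_{(n)}^t$ lowers weights on $P'$ by $\Delta-n-1$. So for $u\in\overline U$ and $\xi\in P'$, the vector $u^t_{(n)}\xi$ is a finite sum. It depends on only finitely many components of $u$, and it vanishes for $n\ll0$ uniformly in $u$. The transpose of \eqref{eq:Borcherds} therefore holds on $P'$ for all elements of $\overline U$, with finite sums.

Restrict these operators to $\W_1\subset\overline U$. As in the construction of contragredient modules \cite[\S5.2]{FHL}, the formula
\[
Y(a,z)=Y^t\big(e^{zL_1}e^{\pi iL_0}z^{-2L_0}a,\ z^{-1}\big)\qquad(a\in\W_1)
\]
makes $P'$ a weak $\W_1$-module. Here $L_0$ and $L_1$ belong to $\W_1$. Since the formula can be inverted, the modes of this module span the same space of operators as the $a^t_{(n)}$.

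For fixed $\xi$ and $n$, the map $u\mapsto u_{(n)}^t\xi$ kills an open subspace of $\overline U$, and $\W_1$ is dense in $\overline U$. Hence the $\W_1$-submodules of $P'$ are exactly its $U$-submodules. For the same reason, $\W_1$-homomorphisms and $U$-homomorphisms between such modules coincide.

The required functor is $Z\mapsto(Z'\otimes\bg^{\otimes N})'$. Indeed, tensoring with $\bg^{\otimes N}$ is exact and fully faithful and preserves simplicity, by the Stone--von Neumann theorem.
\end{proof}

\begin{remark}
The functor $\HH_x$ is exact on sequences obtained by reducing exact sequences of finitely generated modules in $\KL^k(\g)$. We do not know whether it is exact on all of $\mathcal C^1(\W_1)$. Applied to Weyl modules, Theorem \ref{thm:C}(2) is the analogue of \cite[Theorem C]{FFFN} for all types and all non-critical levels.
\end{remark}

\section{Collapsing levels and quasi-lisse vertex algebras}\label{sec:applications}

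\begin{proof}[Proof of Corollary \ref{cor:iso}]
Let $V$ be the common vertex algebra and $x$ the given point. The slice of $\widehat V_x$ depends only on $V$ and $x$. By \eqref{eq:simple}, it is isomorphic both to $\overline{\W^k(\g,\OO_2)/J}$ and to $\overline{\W^{k'}(\g',\OO_2')/J'}$, for proper ideals $J$ and $J'$. Lemma \ref{lem:recover} gives
\[
\W^k(\g,\OO_2)/J\simeq\W^{k'}(\g',\OO_2')/J'.
\]
Each side has a unique simple quotient, and the corollary follows.
\end{proof}

We make this explicit for collapsing levels. Let $\g'$ be a simple ideal of the centralizer of the triple $(e,h,f)$. Suppose that its currents generate the simple $\W$-algebra, so that $\W_k(\g,f)\simeq L_{k'}(\g')$, with $k$ and $k'$ non-critical. Let $f'\in X_{L_{k'}(\g')}$ be nilpotent and let $x\in S_f$ be the corresponding point.

The homogeneous linear coordinates of $S_f$ restrict to equivariant homogeneous polynomials on $X_{L_{k'}(\g')}$. Those that are $\g'$-invariant vanish at $f'$. Those of non-integral weight vanish identically. So do those on which the centre of the simply connected group of $\g'$ acts by a non-trivial character. If every summand of the $\g'$-module $\g^e/\g'$ is of one of these three kinds, then $x=f+f'$, and Corollary \ref{cor:iso} gives
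\begin{equation}\label{eq:collapse}
\W_k(\g,f+f')\simeq\W_{k'}(\g',f').
\end{equation}

The condition holds in every type when $f$ is minimal, because then $\g^e=\g^e_0\oplus\g_{1/2}\oplus\C e$. The collapsing levels for minimal $f$ are listed in \cite{AKMPP}.

It also holds for the partition $(q^m,1^s)$ in $\sll_n$, with $\g'=\sll_s$ and $q,s\ge2$. For $q$ coprime to $n$, the level $-n+n/q$ collapses to $L_{-s+s/q}(\sll_s)$ \cite[\S8]{AEM}. The associated variety of the latter consists of the nilpotent elements with Jordan blocks of size at most $q$ \cite{Ara15a}. So for every partition $\nu$ of $s$ with parts at most $q$, \eqref{eq:collapse} reads
\[
\W_{-n+n/q}\big(\sll_n,\OO_{(q^m,\nu)}\big)\simeq\W_{-s+s/q}(\sll_s,\OO_\nu).
\]
These are the isomorphisms of \cite[Conjecture 8.11]{AEM}, here as isomorphisms of vertex algebras.

\begin{proof}[Proof of Theorem \ref{thm:D}]
Take for $x$ a general point of the given component, so that the Poisson bracket has rank $2N=\dim_xX_V$ at $x$. Put $A=\Sl(\widehat V_x)$. Then $\widehat V_x\simeq A\hot\bg^{\otimes N}$. The kernel of $V\to\widehat V_x$ is a proper ideal, hence zero. It remains to show that $A$ is the completion of a lisse graded vertex algebra.

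Let $\Li^p\subset F^{2p}A$ be the closed span of the vectors
\[
b^1_{(-n_1-1)}\cdots b^r_{(-n_r-1)}\wun\qquad(b^i\in A,\ n_i\ge0,\ \textstyle\sum_in_i\ge p).
\]
This is Li's filtration \cite{Li05}. Its basic property follows from \eqref{eq:Borcherds} alone, and so holds here: $\gr_{\Li}A$ is a commutative differential algebra, topologically generated by $R=A/\Li^1$.

Dividing $A\hot\bg^{\otimes N}$ by the closure of $C_2$ identifies the completion of $R_V$ at $x$ with a power series ring over $R$ in $2N$ variables. So $R$ is a finite-dimensional local algebra. Consequently $\gr^p_{\Li}A$ is finite-dimensional, and is spanned by products
\begin{equation}\label{eq:jets}
\partial^{n_1}r_1\cdots\partial^{n_s}r_s,\qquad\textstyle\sum_in_i=p,
\end{equation}
with $r_i$ in the nilradical of $R$.

The projector $\pi\colon\widehat V_x\to A$ commutes with left and right products by elements of $A$. Hence the continuous operator $D=\pi\circ L_0|_A$ satisfies $D\wun=0$ and
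\[
D(a_{(n)}b)=(Da)_{(n)}b+a_{(n)}Db-(n+1)\,a_{(n)}b .
\]
So $D$ preserves each $\Li^p$, acts on $R$ as a derivation, and satisfies $[D,\partial]=\partial$. Take the $r_i$ from a basis of generalized eigenvectors. Then the eigenvalue of $D$ on \eqref{eq:jets} has real part at least $p-cs$, for a constant $c\geq0$.

Each $\partial^nr_i$ is nilpotent, since a derivation preserves the nilradical in characteristic zero. Thus, for every $l\ge1$, a non-zero product \eqref{eq:jets} has at most $s_l$ factors with $n_i\le l$, where $s_l$ does not depend on $p$. This gives $s\le s_l+p/l$. Choosing $l>c$, we see that the real parts of the eigenvalues of $D$ on $\gr^p_{\Li}A$ tend to $+\infty$ with $p$.

Therefore $A=\prod_hB_h$, where the $B_h$ are the finite-dimensional generalized eigenspaces of $D$. The sum $B=\bigoplus_hB_h$ is closed under products and its weights have real parts bounded below, so it is a vertex algebra. Finally $B/C_2(B)\simeq R$, so $B$ is lisse.
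\end{proof}

\end{document}
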